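\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\BB}{\mathfrak{B}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\EP}{EP}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}

\title{Multiplicities for $p$-adic symmetric spaces:\\ The Euler--Poincar\'e formula of Prasad and Wan}
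\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be the fixed point group of an involution of a reductive $p$-adic group $G$. A conjecture of Prasad and Wan expresses the alternating sum of the dimensions of the spaces $\Ext^i_H(\pi,\chi)$ through the germs of the character of $\pi$. We prove it for every symmetric pair, every $p$ and every $\pi$ whose regular germ coefficients agree at certain points of $H$. This covers all stable characters, all representations of inner forms of general linear groups, and all representations in the case of Galois pairs. We show by an example that the condition cannot be dropped. The proof rests on a resolution of the space of functions on $G/H$ over the Bruhat--Tits building, which computes the $\Ext$-groups of every $\pi$.
\end{abstract}

\section{Introduction}

For a finite group, the multiplicity of a representation of a subgroup is an average of character values. Waldspurger~\cite{Wal} found a $p$-adic analogue for the orthogonal Gross--Prasad model, in which the values of the character at singular points are replaced by the leading coefficients of its local expansion. After similar formulas had been proved for other models, Wan~\cite{Wan} proposed a geometric multiplicity for all spherical pairs. It should equal the multiplicity for supercuspidal representations. Following Prasad~\cite{Pr}, it should equal the Euler--Poincar\'e characteristic
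\[\EP_H(\pi,\chi)=\sum_i(-1)^i\dim\Ext^i_H(\pi,\chi)\]
for all representations of finite length.

For symmetric pairs the following cases were known. The group case is Kazhdan's orthogonality conjecture, proved by Schneider--Stuhler~\cite{SS} and Bezrukavnikov~\cite{Be}. Beuzart-Plessis~\cite{BP1} computed the multiplicities of square-integrable representations for Galois pairs. The closest work to ours is that of Beuzart-Plessis and Wan~\cite{BW}, who develop a local trace formula for the coregular symmetric pairs and apply it to supercuspidal and square-integrable representations. Coregularity is a strong restriction, which already fails for $(\GL_3,\mathrm O_3)$. For strongly tempered spherical pairs see~\cite{WZ}. In this article the symmetric pair is arbitrary.

Let $F$ be a finite extension of $\mathbb Q_p$, let $G$ be the group of points of a connected reductive $F$-group with an involution $\sigma$, and put $H=G^\sigma$. Let $Z$ be the largest split central torus of $G$ contained in $H$, and let $\chi$ be a finite dimensional smooth representation of $H$. We assume that $Z$ acts by one fixed character on all representations, and we compute $\Ext$ under this condition. The geometric side is built from the following data.
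\begin{itemize}
\item For semisimple $t\in G$ we write $G_t$ for the connected centralizer, $\mf d_t$ for its derived Lie algebra and $N_t$ for the number of its positive absolute roots. Near $t$ the character $\Theta_\pi$ is a combination of Fourier transforms of nilpotent orbits of $\mf g_t$. We denote by $c_\pi(t)$ the mean of the coefficients of the regular orbits.
\item $\mc T$ is a set of representatives for the $H$-classes of $\sigma$-stable maximal tori $T$ such that $T^\sigma/Z$ is compact. We give $T^\sigma/Z$ volume one and put $W_H(T)=N_H(T)/T^\sigma$.
\item $T^\natural$ is the set of elements of $T^\sigma$ which are regular in the centralizer $M_T$ of the split part of $T$.
\end{itemize}
A semisimple $t\in H$ always satisfies $\dim\mf d_t^\sigma\geq N_t$. We call $t$ \emph{critical} if equality holds and $\mf d_t\neq0$. We call $\pi$ \emph{balanced} if at every critical $t$ all regular nilpotent orbits have the same coefficient.

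\begin{theorem}[see~\ref{thmMain}]\label{thmIntro}
Let $\pi$ be a balanced virtual representation of $G$ of finite length. Then
\begin{equation}\label{eqMain}
\EP_H(\pi,\chi)=\sum_{T\in\mc T}\frac1{|W_H(T)|}\int_{T^\natural/Z}|W(G_t,T)|\,D^H(t)\,c_\pi(t)\tr\chi(t^{-1})\,dt,
\end{equation}
and the integrals converge absolutely. Here $D^H(t)=|\det(1-\Ad t\mid\mf h/\mf h_t)|$ and $W(G_t,T)=N_{G_t}(T)/T$.
\end{theorem}

The right hand side is Wan's geometric multiplicity, arranged by tori, see Remark~\ref{remWan}. For supercuspidal $\pi$ the left hand side is $\dim\Hom_H(\pi,\chi)$. Open subgroups of finite index in $H$ are included, by inducing $\chi$. The hypothesis holds in the following cases, see Corollary~\ref{corCases}:
\begin{itemize}
\item for every symmetric pair, if $\Theta_\pi$ is stable;
\item for every $\pi$ and every involution, if $G=\GL_m(D)$ for a division algebra $D$;
\item for every $\pi$, if $(G,H)$ is a Galois pair.
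\end{itemize}
The hypothesis cannot be removed. For $(\SL_3,\SO_3)$ we find supercuspidal representations for which~\eqref{eqMain} fails, even if one averages over a subset of the regular orbits as in~\cite{Wan}. We do not determine the correct weights for unbalanced characters. The next theorem, however, has no such hypothesis, and it holds over every non-archimedean local field of characteristic different from two.

\begin{theorem}[see~\ref{thmResolution}]
Let $\pi$ be of finite length and let $r$ be a large integer. Then $\Ext^*_H(\pi,\chi)$ is the cohomology of a finite dimensional complex with terms $\bigoplus_\tau\Hom_{H_\tau}(\pi^{G_{\tau,r+}},\chi)$, where $\tau$ runs through the $H$-orbits of $\sigma$-fixed simplices of a given dimension in the subdivided building of $G$.
\end{theorem}

The starting point is the cohomology argument of Stevens~\cite{St} and Kurinczuk--Stevens~\cite{KS}, which Skodlerack~\cite{Sk} uses to descend intertwining from $\GL_m(D)$ to a classical group: a coset of a pro-$p$-group which is stable under an involution contains a fixed point. We apply it at the midpoint of a point of the building and its mirror image. This identifies the module which our complex resolves, and it gives an exact truncated trace formula. That formula replaces the estimates of the local trace formula. The rest of the proof is a homogeneity argument at the singular points.

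Several further ideas are borrowed. Resolutions over the building are due to~\cite{SS}, and consistent systems of idempotents to Meyer--Solleveld~\cite{MS}. The distance to the fixed point set was used for the Steinberg representation by Broussous--Court\`es~\cite{BC}, and Proposition~\ref{propMidpoint} is a sharp relative of the wavefront lemma, see~\cite{BO}. Quasi-characters, the use of homogeneity, and the computation of constants by parabolic induction come from~\cite{Wal} and~\cite{BP2}.

The example for $(\SL_3,\SO_3)$ is given in the appendix.

\section{Symmetric pairs and the building}

\subsection{Fixing notation}

Up to and including Section~\ref{subsecTrace}, $F$ is any non-archimedean local field of characteristic different from two, with residue characteristic $p$. Representations are smooth and complex. We keep $G,\sigma,H,Z$ and $\chi$ from the introduction, and we allow $\sigma=1$. The character by which $Z$ acts on $\chi$ is called $\zeta$. We fix Haar measures on $G$, $H$ and $Z$, where the maximal compact subgroup of $Z$ has volume one.

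Let $A_G$ be the split centre of $G$ and let $v_G:G\to\mf a_G=X_*(A_G)\otimes\mathbb R$ be the Harish-Chandra homomorphism. The group $G^\flat=v_G^{-1}(\mf a_G^\sigma)$ is open and normal, and it contains $H$ and all compact subgroups. The index of $G^\flat A_G$ in $G$ is finite.

We put $X=G/H$. A point $s=gH$ defines the involution $\sigma_s=\Ad(g)\circ\sigma\circ\Ad(g)^{-1}$, with fixed point group $H_s=gHg^{-1}$.

\subsection{Filtration subgroups}

Let $\BB$ be the reduced building of $G$, with a CAT(0) metric $d$ invariant under $G$ and $\sigma$. A \emph{simplex} is an open simplex of the barycentric subdivision. An automorphism which stabilizes a simplex fixes its closure pointwise. Hence every $\BB^{\sigma_s}$ is a convex subcomplex. Stabilizers are denoted by subscripts, and those in $G^\flat$ are compact modulo $Z$.

For an integer $r\geq1$ we write $U_x=G_{x,r+}$ for the Moy--Prasad group, formed with the minimal congruent filtration on tori. It is an open pro-$p$-group which only depends on the facet of $x$, and the family $(U_x)$ is equivariant under $G$ and $\sigma$. We need three standard properties, see~\cite{KP} and~\cite[Chapter I]{SS}.
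\begin{itemize}
\item[(U1)] If $x$ lies in the closure of the facet of $y$, then $U_x\subseteq U_y$, and $U_y$ fixes pointwise every facet whose closure contains $x$.
\item[(U2)] If $y\in[x,z]$, then $U_y=(U_y\cap U_x)(U_y\cap U_z)$. This comes from the root group factorization and also holds for $r=0$.
\item[(U3)] If $F$ has characteristic zero and $r$ is large, then $\exp$ maps a lattice $\mf u_x$ bijectively onto $U_x$ and preserves normalized Haar measures. The same holds for the fixed points of any $\sigma_s$ which fixes $x$.
\end{itemize}
An irreducible representation has \emph{depth at most $r$} if it has a non-zero $U_x$-fixed vector for some $x$.

\begin{theorem}[\cite{MP}, \cite{Vi}~II.5, see also~\cite{BKV}]\label{thmDepth}
Every representation $V$ is the direct sum of $V_{\leq r}=\sum_xV^{U_x}$, all of whose irreducible subquotients have depth at most $r$, and a subrepresentation without non-zero $U_x$-fixed vectors for any $x$. Parabolic induction respects this decomposition.
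\end{theorem}

For $x\in\BB$ we put $X_x=\{s\in X\mid\sigma_s(x)=x\}$. This set is open, closed and $G_x$-stable, and it only depends on the simplex of $x$.

\begin{lemma}\label{lemFinite}
If $X'$ is a finite union of $G^\flat$-orbits in $X$, then $X'\cap X_x$ is compact. The group $H$ has finitely many orbits on the simplices of $\BB^\sigma$.
\end{lemma}

\begin{proof}
The map $gH\mapsto g\sigma(g)^{-1}$ is a homeomorphism from $X$ onto a closed subset of $G$. The elements in the image of $X'\cap X_x$ send $\sigma(x)$ to $x$, and $v_G$ takes finitely many values on them. This proves compactness. For a simplex $\tau$, the $H$-orbits of simplices of $\BB^\sigma$ in $G^\flat\tau$ correspond to the $G^\flat_\tau$-orbits on the compact set $(G^\flat/H)\cap X_\tau$. These orbits are open, and $G^\flat$ has finitely many orbits of simplices.
\end{proof}

We call $r$ \emph{admissible} if $\chi$ is trivial on $H\cap U_x$ for all $x\in\BB^\sigma$ and if, in case $p=2$, the conclusion of (U3) holds. All large $r$ are admissible, by the lemma. From now on $r$ is admissible.

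\section{The cohomology argument at midpoints}

The result of this section is the only place in the construction of the resolution where we need more than the convexity of the sets $\BB^{\sigma_s}$.

\begin{proposition}\label{propMidpoint}
Let $x\in\BB$ and $s\in X$, and let $y$ be the midpoint of $[x,\sigma_s(x)]$. Then
\[U_y=(U_y\cap U_x)(U_y\cap H_s).\]
\end{proposition}

We use the following statement.

\begin{lemma}[\cite{KS}~2.7(ii)(a), \cite{Sk}~Section 3]\label{lemStevens}
Let a finite $l$-group $\Gamma$, $l\neq p$, act continuously on a Hausdorff topological group, and let $K'$ and $K''$ be $\Gamma$-stable pro-$p$-subgroups. Then every $\Gamma$-stable double coset $K'gK''$ contains a $\Gamma$-fixed point.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{propMidpoint}]
The group $K=U_y$ is $\sigma_s$-stable. Put $K_1=K\cap U_x$ and $K_2=\sigma_s(K_1)$. Then $K=K_1K_2$ by (U2).

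Case 1: $p$ is odd. For $k\in K$ write $k\sigma_s(k)^{-1}=k_1^{-1}k_2$ with $k_i\in K_i$. Then $k_1k=k_2\sigma_s(k)$ lies in $K_1k\cap\sigma_s(K_1k)$. This intersection is therefore a $\sigma_s$-stable coset of $K_1\cap K_2$. It contains an element of $H_s$ by Lemma~\ref{lemStevens}, so $k\in K_1(K\cap H_s)$.

Case 2: $p=2$. Then $F$ has characteristic zero, and we pass to the lattices $\mf k,\mf k_1,\mf k_2$ given by (U3). From $[K:K_1]=[K_2:K_1\cap K_2]$ we get $\mf k=\mf k_1+\sigma_s(\mf k_1)$. The identity $Y_1+\sigma_sY_2=(Y_1-Y_2)+(Y_2+\sigma_sY_2)$ gives $\mf k=\mf k_1+\mf k^{\sigma_s}$. Hence $[K:K_1]=[K\cap H_s:K_1\cap H_s]$, again by (U3), and the assertion follows.
\end{proof}

\section{The Euler--Poincar\'e function of $(G,H)$}

\subsection{First definitions}

We regard $V=\ind_H^G\chi^\vee$ as the space of compactly supported smooth sections of a vector bundle on $X$. Let $e_x$ be the projection of $V$ onto $V^{U_x}$. It commutes with multiplication by $1_{X_x}$, so $E_x=1_{X_x}e_x$ is an idempotent. It only depends on the simplex $\tau$ of $x$, and we also write $E_\tau$.

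\begin{lemma}\label{lemIdempotents}
\begin{enumerate}
\item If $y\in[x,z]$, then $E_xE_yE_z=E_xE_z$.
\item For $y$ in a small ball around $x$ the idempotents $E_y$ commute with each other, and $E_yE_x=E_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (U2) we have $e_y=e'e''$, where $e'$ and $e''$ average over $U_y\cap U_x$ and $U_y\cap U_z$. The operator $e''$ commutes with $1_{X_y}$ and $1_{X_z}$. Thus
\[E_xE_yE_z=1_{X_x}e_xe'e''1_{X_y}1_{X_z}e_z=e_x1_{X_x\cap X_y\cap X_z}e_z.\]
This is $E_xE_z$, because an isometry which fixes $x$ and $z$ fixes $y$. For $y,y'$ near $x$ the group $U_y$ fixes $y'$, by (U1). So it normalizes $U_{y'}$ and stabilizes $X_{y'}$, which gives the commutativity. Finally $U_x\subseteq U_y$ and $X_y\subseteq X_x$.
\end{proof}

For a simplex $\tau$ of $\BB^\sigma$ we extend $\chi|_{H_\tau}$ to a representation $\chi_\tau$ of $K_\tau=H_\tau U_\tau$ which is trivial on $U_\tau$. The inclusions between the spaces $E_\tau V$ define a chain complex of representations of $G$, with terms
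\begin{equation}\label{eqChains}
C_i=\bigoplus_{\dim\tau=i}E_\tau V\cong\bigoplus_{\tau\in H\backslash\BB^\sigma,\ \dim\tau=i}\ind_{K_\tau}^G\chi_\tau^\vee .
\end{equation}
To see the isomorphism, decompose $E_\tau V$ according to the $U_\tau$-orbits on $X_\tau$.

Let $\psi_\tau$ be the character of $\chi_\tau^\vee$, extended by zero to $G$. The \emph{Euler--Poincar\'e function of level $r$} is
\[f_r=f_r^G=\sum_{\tau\in H\backslash\BB^\sigma}\frac{(-1)^{\dim\tau}}{\vol(K_\tau/Z)}\,\psi_\tau .\]

\subsection{The resolution}

\begin{theorem}\label{thmResolution}
The complex $C_*$ is a resolution of $V_{\leq r}$. If $\pi=\pi_{\leq r}$ has finite length, then $\Ext^*_H(\pi,\chi)$ is the cohomology of a finite dimensional complex with terms
\[\bigoplus_{\tau\in H\backslash\BB^\sigma,\ \dim\tau=i}\Hom_{H_\tau}(\pi^{U_\tau},\chi),\]
and $\EP_H(\pi,\chi)=\tr\pi(f_r)$, where $\pi(f_r)$ is defined by integration over $G/Z$.
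\end{theorem}

We prove a more precise statement for balls. Fix a point $o\in\BB$ and a finite union $X'$ of $G^\flat$-orbits in $X$. Let $V'$ be the space of sections supported on $X'$. For real $n\geq0$ let $\BB_n$ be the closed ball of radius $n$ around $o$, and put
\[V'_n=\sum_{x\in\BB_n}E_xV',\qquad X'_n=\bigcup_{x\in\BB_n}(X'\cap X_x).\]
By Lemma~\ref{lemFinite} the space $V'_n$ is finite dimensional and $X'_n$ is compact. Let $\mc F$ be the constructible sheaf on $\BB$ with stalks $(E_xV')^*$, whose generization maps are the restrictions of linear forms.

\begin{proposition}\label{propBalls}
\begin{enumerate}
\item We have $H^0(\BB_n,\mc F)=(V'_n)^*$, and $H^i(\BB_n,\mc F)=0$ for $i>0$.
\item $(V'_n)^{U_o}$ is the space of all $U_o$-invariant sections supported on $X'_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Step 1: The local structure of $\mc F$. Let $z\in\BB$ and let $\mc N$ be a small ball around $z$. By Lemma~\ref{lemIdempotents}(2) the space $E_zV'$ is a direct sum of joint eigenspaces $V_C$ of the idempotents $E_y$, $y\in\mc N$. Here $C$ denotes the set of $y\in\mc N$ for which $E_y$ acts as the identity. If $V_C\neq0$, then $C$ is closed in $\mc N$ and contains the points of $\mc N$ in the simplex of $z$. It is convex by Lemma~\ref{lemIdempotents}(1). The sheaf $\mc F|_{\mc N}$ is the direct sum of the constant sheaves $V_C^*$ on the sets $C$.

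Let $E'_z$ be the sum of the projections onto those $V_C$ for which no point of $C$ is closer to $o$ than $z$. If $E'_z\neq0$, then $z$ is the point of its simplex which is nearest to $o$. So a bounded set contains only finitely many such $z$. We claim:
\begin{equation}\label{eqTriangular}
E'_zE_y=0\quad\text{if }y\neq z\text{ and }d(o,y)\leq d(o,z).
\end{equation}
Indeed, a point $w\neq z$ on $[z,y]$ near $z$ is strictly closer to $o$ than $z$. Hence $E'_zE_w=0$, and $E'_zE_y=E'_zE_zE_wE_y=0$.

Step 2: The first assertion. We show by continuous induction on $n$ that the higher cohomology vanishes and that $(V')^*\to H^0(\BB_n,\mc F)$ is onto. This suffices, since the kernel is the annihilator of $V'_n$. The case $n=0$ is clear.

The function $d(o,\cdot)^2$ is a polynomial on every simplex. By semialgebraic triviality, the cohomology of $\BB_n$ agrees with that of the slightly larger closed balls, and the cohomology of the open ball $\BB_n^\circ$ agrees with that of the slightly smaller closed balls. So we only have to pass from $\BB_n^\circ$ to $\BB_n$.

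Let $j:\BB_n^\circ\to\BB_n$ be the inclusion and let $d(o,z)=n$. In the notation of Step 1 each set $C\cap\BB_n^\circ$ is convex, so it is contractible or empty. Therefore $j^*\mc F$ has no higher direct images, and $\mc F\to j_*j^*\mc F$ is onto on $\BB_n$. The kernel is the sum of the skyscraper sheaves $(E'_zV')^*$ at the points of the sphere. This gives the vanishing and an exact sequence
\[0\to\bigoplus_{d(o,z)=n}(E'_zV')^*\to H^0(\BB_n,\mc F)\to H^0(\BB_n^\circ,\mc F)\to0.\]
By~\eqref{eqTriangular} an element $\ell\in(E'_zV')^*$ is the image of $\ell\circ E'_z\in(V')^*$. This proves the surjectivity.

Step 3: The second assertion. The elements of $V'_n$ are supported on $X'_n$. Conversely let $\phi$ be a $U_o$-invariant section supported on one orbit $U_os$ in $X'_n$, and let $y$ be the midpoint of $[o,\sigma_s(o)]$. Since $\sigma_s$ fixes a point of $\BB_n$, we have $d(o,\sigma_s(o))\leq2n$, and so $y\in\BB_n$.

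As $r$ is admissible, there is a $U_y$-invariant section $\phi'$ supported on $U_ys$ with $\phi'(s)=\phi(s)$. It lies in $E_yV'$. Proposition~\ref{propMidpoint} gives $U_ys=(U_y\cap U_o)s$. Thus $\phi'$ is the restriction of $\phi$ to an open subset of $U_os$, and $e_o\phi'$ is a non-zero multiple of $\phi$. The space $V'_n$ is $U_o$-stable, so it contains $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmResolution}]
The complex $C_*$ is a direct sum over the $G^\flat$-orbits $X'$, and the dual of each summand computes $H^*(\BB,\mc F)$. We let $n$ tend to infinity in Proposition~\ref{propBalls}(1), where the transition maps are surjective. It follows that $C_*$ is a resolution of $\sum_xE_xV$. This space is $V_{\leq r}$ by Proposition~\ref{propBalls}(2).

The groups $K_\tau$ are compact modulo $Z$, so the $C_i$ are projective among the representations on which $Z$ acts by $\zeta^{-1}$. Frobenius reciprocity, duality and Theorem~\ref{thmDepth} give
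\[\Ext^i_H(\pi,\chi)=\Ext^i_G(\pi,V^\vee)=\Ext^i_G(V,\pi^\vee)=\Ext^i_G(V_{\leq r},\pi^\vee).\]
We now apply $\Hom_G(-,\pi^\vee)$ to~\eqref{eqChains}.
\end{proof}

\subsection{A truncated trace formula}\label{subsecTrace}

\begin{definition}
A function $f\in C_c^\infty(G)$ is called \emph{proper} if for every $\psi\in C_c^\infty(G)$ the function $x\mapsto\int_Gf(g)\psi(x^{-1}gx)\,dg$ has compact support modulo $A_G$. Its integral over $G/A_G$ then defines an invariant distribution $\psi\mapsto\theta_f(\psi)$. We use the same terms on Lie algebras.
\end{definition}

Let $R$ be a finite union of $G^\flat$-cosets which represents $G/G^\flat A_G$. We normalize the integral over $G/A_G$ to be the integral over $R/Z$, and we take $X'=R/H$. The value $\theta_f(f_r)$ makes sense, because $v_G$ is bounded on the support of $f$.

\begin{proposition}\label{propTrace}
Let $f$ be a proper function supported in $G^\flat_o$. Then for all large $r$
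\[\theta_f(f_r)=\lim_{n\to\infty}\int_{X'_n}\int_Hf(xhx^{-1})\tr\chi(h^{-1})\,dh\,dx .\]
\end{proposition}

\begin{proof}
Choose $r$ such that $f$ is $U_o$-bi-invariant. The double integral is the trace of $f$ on the sections supported on $X'_n$. By Proposition~\ref{propBalls}(2) it equals $\tr(f\mid V'_n)$.

An element $g\in G_o^\flat$ permutes the sets $\tau\cap\BB_n$ and fixes pointwise those which it stabilizes. So Proposition~\ref{propBalls}(1) gives
\[\tr(g\mid V'_n)=\sum_{g\tau=\tau}\epsilon_n(\tau)\tr(g\mid E_\tau V'),\]
where $\epsilon_n(\tau)$ is the Euler characteristic with compact supports of $\tau\cap\BB_n$. We integrate against $f$ and use~\eqref{eqChains}:
\[\tr(f\mid V'_n)=\sum_{\tau\in H\backslash\BB^\sigma}\ \sum_{x\in R/K_\tau}\epsilon_n(x\tau)\int_Gf(g)\psi_\tau(x^{-1}gx)\,dg .\]
Only finitely many of these integrals are non-zero, because $f$ is proper. For large $n$ the corresponding simplices lie in $\BB_n$, so that $\epsilon_n(x\tau)=(-1)^{\dim\tau}$. The sum is then $\theta_f(f_r)$.
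\end{proof}

\subsection{Parabolic descent}

From now on $F$ has characteristic zero. We say that an invariant function has \emph{bounded support} if its support is compact modulo conjugation. A parabolic subgroup $Q$ is called \emph{relevant} if $\sigma(Q)$ is opposite to $Q$ and $\sigma$ acts by inversion on $A_{M_Q}/Z$, where $M_Q=Q\cap\sigma(Q)$. The previous sections then apply to $M_Q$, with the same $Z$ and the restriction of $\chi$.

Let $P$ be a parabolic subgroup with Levi factor $M$. Let $\mc Q(P)$ represent the $H$-classes of relevant conjugates of $P$. A representation $\rho$ or an invariant function $\theta$ of $M$ gives by conjugation an object $\rho_Q$ or $\theta_Q$ on $M_Q$.

\begin{proposition}\label{propParabolic}
For large $r$, every locally integrable invariant function $\theta$ on $M$ of bounded support satisfies
\[(\Ind_P^G\theta)(f^G_r)=\sum_{Q\in\mc Q(P)}\theta_Q(f_r^{M_Q}).\]
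\end{proposition}

\begin{proof}
We first show for an irreducible representation $\rho$ of $M$ that
\begin{equation}\label{eqGeomLemma}
\EP_H(\Ind_P^G\rho,\chi)=\sum_{Q\in\mc Q(P)}\EP_{M_Q^\sigma}(\rho_Q,\chi).
\end{equation}
We use the geometric lemma for symmetric pairs, see~\cite{HW} and~\cite{Of}. The group $H$ has finitely many orbits on the conjugates $Q$ of $P$. Each $Q$ has a Levi factor $M'$ containing a $\sigma$-stable maximal split torus. Put $L=M'\cap\sigma(M')$. Then $Q\cap H$ is the semidirect product of $L^\sigma$ and a unipotent group, and the latter projects onto the unipotent radical of the parabolic subgroup $M'\cap\sigma(Q)$ of $M'$. The representation $\chi$ is trivial on unipotent elements. By Shapiro's lemma the orbit of $Q$ therefore contributes $\EP_{L^\sigma}(\rho_L,\chi\delta)$. Here $\rho_L$ is a Jacquet module of $\rho$, the character $\delta$ is positive and trivial on $Z$, and $\Ext$ is still taken with respect to $Z$.

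Let $Z_L$ be the largest split central torus of $L$ fixed by $\sigma$, and suppose $Z_L\neq Z$. We may assume that $Z_L$ acts by a character on each of the two arguments. If the characters differ, then all $\Ext$-groups vanish. Otherwise the Hochschild--Serre spectral sequence shows that the contribution is the product of the Euler characteristic of a non-zero lattice with an Euler--Poincar\'e characteristic relative to $Z_L$. The second factor is finite by Theorem~\ref{thmResolution}, so the product is zero. If $Z_L=Z$, then $\sigma$ inverts $A_L/Z$, so $Q$ is relevant and $L=M_Q$. We can then omit $\delta$, by Theorem~\ref{thmResolution}. This proves~\eqref{eqGeomLemma}.

It follows that $\tr(\Ind_P^G\rho)(f_r^G)=\sum_Q\tr\rho_Q(f_r^{M_Q})$ if $\rho$ has depth at most $r$. For the other $\rho$ both sides vanish, by Theorem~\ref{thmDepth}. So the constant term of $f_r^G$ along $P$ and the sum of the functions $f_r^{M_Q}$, moved to $M$, have the same trace on every irreducible representation on which $Z$ acts by $\zeta$. By Kazhdan's density theorem~\cite{Ka} they have the same regular orbital integrals. The Weyl integration formula finishes the proof.
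\end{proof}

\section{Quasi-characters}

\subsection{First definitions}

For a nilpotent orbit $\mc O$ let $\hat\mu_{\mc O}$ be the Fourier transform of its invariant measure. A \emph{quasi-character} of $G$ is an invariant function $\theta$ which has at every semisimple $t$ an expansion
\[\theta(t\exp Y)=\sum_{\mc O}c_{\theta,\mc O}(t)\hat\mu_{\mc O}(Y)\]
for regular $Y$ near $0$ in $\mf g_t$, where $\mc O$ runs through the nilpotent $G_t$-orbits. The definition on a Lie algebra is analogous. We define $c_\theta(t)$ and the term balanced as in the introduction, with $c_\theta(t)=0$ if there is no regular nilpotent orbit. A semisimple element $t$ is \emph{regular} if $G_t$ is a torus.

Put $D^G(t)=|\det(1-\Ad t\mid\mf g/\mf g_t)|$. For a connected reductive subgroup $L$ of maximal rank and an invariant function $\theta$ on $L$ we define $i_L^G\theta$ at strongly regular $g$ by
\[D^G(g)^{1/2}(i_L^G\theta)(g)=\sum_yD^L(y)^{1/2}\theta(y),\]
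where $y$ runs through the $L$-classes in $L$ which are $G$-conjugate to $g$. This operation is transitive, and it is parabolic induction if $L$ is a Levi subgroup. We use the same notation for Lie algebras. We need the following facts.

\begin{theorem}[\cite{HC}, \cite{Wal}, \cite{BP2}~Chapter 4]\label{thmHC}
\begin{enumerate}
\item Characters and the functions $\hat\mu_{\mc O}$ are quasi-characters. For a quasi-character $\theta$ the function $(D^G)^{1/2}\theta$ is locally bounded.
\item The germs of the $\hat\mu_{\mc O}$ at $0$ are linearly independent, and $\hat\mu_{\mc O}(\lambda Y)=|\lambda|^{-\dim\mc O/2}\hat\mu_{\mc O}(Y)$ for $\lambda\in F^{\times2}$.
\item Regular nilpotent orbits exist only for quasi-split groups, and the adjoint group permutes them transitively. We normalize their measures such that $\sum_{\mc O\text{ regular}}\hat\mu_{\mc O}=i_{\mf t}^{\mf g}1$, where $\mf t$ is a Cartan subalgebra of a Borel subalgebra.
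\item Let $\Omega\subseteq\mf g$ be invariant and compact modulo conjugation. The Fourier transforms of the invariant distributions supported on $\Omega$ are locally integrable functions, and their restrictions to a given lattice span a finite dimensional space.
\item A test function whose regular orbital integrals vanish is annihilated by all invariant distributions.
\item The Fourier transform commutes with parabolic induction, and it preserves the space of quasi-characters of bounded support.
\end{enumerate}
\end{theorem}

If $T$ is a maximal torus of a Borel subgroup of $G_t$, then the first three assertions give
\begin{equation}\label{eqLimit}
\lim_{t'\to t,\ t'\in T\text{ regular}}D^G(t')^{1/2}\theta(t')=|W(G_t,T)|\,D^G(t)^{1/2}c_\theta(t).
\end{equation}
For a locally integrable invariant function $\theta$ of bounded support we put
\[I(\theta)=I^G(\theta)=\lim_{r\to\infty}\int_G\theta(g)f_r(g)\,dg,\]
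whenever the limit exists.

\subsection{Neighbourhoods of semisimple elements}\label{subsecNbhd}

Let $t\in G$ be semisimple and write $\mf g_t=\mf z_t\oplus\mf d_t$, where $\mf z_t$ is the centre. We fix a faithful algebraic representation of $G\rtimes\langle\sigma\rangle$ and a large integer $k$. Let $\omega_{\mf z}\subseteq\mf z_t$ and $\omega_{\mf d}\subseteq\mf d_t$ be the sets of elements all of whose eigenvalues have valuation at least $k$. Put $\omega_t=\omega_{\mf z}+\omega_{\mf d}$, and let $\Omega_t$ be the union of the conjugates of $t\exp\omega_t$. It is open, closed and compact modulo conjugation.

By Harish-Chandra's descent, $(g,Y)\mapsto gt\exp(Y)g^{-1}$ is an analytic isomorphism from $G\times^{Z_G(t)}\omega_t$ to $\Omega_t$ whose Jacobian has constant absolute value. The expression of an element as $t'\exp Y$ with $Y\in\omega_{t'}$ remains unique if $t'$ runs through the conjugates of both $t$ and $\sigma(t)$. So the element lies in $H$ exactly if $\sigma$ fixes $t'$ and $Y$.

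Let $t_1,\ldots,t_l$ represent the $H$-classes in $H$ which are $G$-conjugate to $t$, where $l=0$ is possible, and put
\[m_i=\dim\mf d_{t_i}^\sigma .\]
We have $m_i\geq N_t$, because over an algebraic closure $\mf d_{t_i}^\sigma$ and a suitable Borel subalgebra span $\mf d_{t_i}$. By the above,
\begin{equation}\label{eqPieces}
H\cap\Omega_t\cong\coprod_iH\times^{Z_H(t_i)}\omega_{t_i}^\sigma .
\end{equation}
We take $k$ so large that the absolute value of the Jacobian and the function $\tr\chi^\vee$ are constant on each piece. We also require the same statements for the conjugates of $t$ in the groups $M_Q$, for relevant $Q$. These are finitely many conditions.

The letter $\lambda$ always denotes a non-zero square in $o_F$. Let $\delta_\lambda:\Omega_t\to\Omega_t$ be the $G$-equivariant map given by
\[\delta_\lambda(t\exp(z+Y))=t\exp(z+\lambda Y),\qquad z\in\omega_{\mf z},\ Y\in\omega_{\mf d}.\]
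It preserves connected centralizers and the pieces of~\eqref{eqPieces}.

Let $a$ be a locally constant function on $\omega_{\mf z}$ and let $\mu$ be a linear combination of the functions $\hat\mu_{\mc O}$ on $\mf d_t$, both invariant under $Z_G(t)$. We denote by $\theta[a,\mu,\lambda]$ the quasi-character which is supported on $\Omega_t$ and has the value
\[a(z)\,\mu(Y)\,1_{\lambda\omega_{\mf d}}(Y)\quad\text{at }t\exp(z+Y).\]
Up to a constant independent of $\lambda$, it is the image under $i_{G_t}^G$ of the function on $t\exp\omega_t$ given by this formula.

\subsection{Homogeneity}

\begin{proposition}\label{propHomogeneity}
Suppose that $\mu$ only involves orbits of dimension $2d$. Then there are constants $b_i$ such that, for all sufficiently small $\lambda$, the limit $I(\theta[a,\mu,\lambda])$ exists and equals $\sum_ib_i|\lambda|^{m_i-d}$.
\end{proposition}

For the proof we write $\mu$ in terms of proper functions.

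\begin{lemma}\label{lemSpan}
The function $\mu1_{\omega_{\mf d}}$ is a finite sum of functions $i_{\mf l'}^{\mf d_t}\theta_\varphi$. Here $\mf l'=\mf l\cap\mf d_t$ for a Levi subgroup $L$ of $G_t$, and $\varphi\in C_c^\infty(\mf l'\cap\omega_{\mf d})$ is proper for the action of $L$.
\end{lemma}

\begin{proof}
By~\ref{thmHC}(6) the function $\mu1_{\omega_{\mf d}}$ is the Fourier transform of an invariant distribution supported on an open and closed invariant set $\Omega$ which is compact modulo conjugation. Choose a lattice $\Lambda$ whose conjugates cover $\omega_{\mf d}$, and let $\mc E$ be the finite dimensional space of~\ref{thmHC}(4) for $\Omega$ and $\Lambda$.

Consider the distributions obtained by integrating the orbital integrals against a function in $C_c^\infty(\mf c_{\rm reg}\cap\Omega)$, for a Cartan subalgebra $\mf c$ of $\mf d_t$. Suppose that their Fourier transforms annihilate $\psi\in C_c^\infty(\Lambda)$. Then the regular orbital integrals of $1_\Omega\hat\psi$ vanish, so $\mc E$ annihilates $\psi$ by~\ref{thmHC}(5). Hence these Fourier transforms span $\mc E$.

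Let $L$ be the Levi subgroup in which $\mf c$ is elliptic. A distribution as above has the form $i_{\mf l'}^{\mf d_t}\theta_{\varphi'}$, where $\varphi'$ is a test function on the elliptic regular set of $\mf l'$. The group $L/A_L$ acts properly on this set, so $\varphi'$ is proper. By Parseval's formula $\hat\varphi'$ is proper, and $\theta_{\hat\varphi'}$ is the Fourier transform of $\theta_{\varphi'}$. Thus $\mu$ agrees on $\omega_{\mf d}$ with a finite sum of functions $i_{\mf l'}^{\mf d_t}\theta_{\hat\varphi'}$. We take $\varphi=1_{\omega_{\mf d}}\hat\varphi'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propHomogeneity}]
Step 1: Reduction to a Levi subgroup. For a pair $(L,\varphi)$ from Lemma~\ref{lemSpan} we define a proper function $\varphi_\lambda$ on $\mf l=\mf z_t\oplus\mf l'$ by $\varphi_\lambda(z+\lambda Y)=a(z)\varphi(Y)$. We regard $\theta_{\varphi_\lambda}$ as a function on $L$ through $Y\mapsto t\exp Y$. Let $N_L$ be the number of positive absolute roots of $L$. By the homogeneity of $\mu$ and of the discriminants, $\theta[a,\mu,\lambda]$ is a linear combination, with coefficients independent of $\lambda$, of the functions
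\begin{equation}\label{eqScaled}
|\lambda|^{N_t-N_L-d}\ i_L^G\theta_{\varphi_\lambda}.
\end{equation}
Let $M$ be the centralizer of $A_L$ in $G$. Then $M_t=L$ and $A_M=A_L$. We write $i_L^G=i_M^Gi_L^M$ and apply Proposition~\ref{propParabolic}. After conjugating the data, we are left with computing $I^M(i_L^M\theta_{\varphi_\lambda})$ when $M=M_Q$ for a relevant $Q$. We may assume $t\in M^\flat$, since $f_r^M$ is supported on $M^\flat$.

Step 2: A proper function on $M$. The set $t\exp\omega_{\mf z}$ lies in the centre of $L$, which is compact modulo $A_M$. So it fixes a point $o$ of the building of $M$. Let $\alpha$ be the characteristic function of a compact open subgroup of $M_o$. We define $h_\lambda\in C_c^\infty(M)$ by
\[h_\lambda(gt\exp(Y)g^{-1})=\int_{Z_M(t)}\alpha(gy)\,\varphi_\lambda(\Ad(y)^{-1}Y)\,dy,\qquad g\in M,\ Y\in\omega_t\cap\mf l,\]
and by zero elsewhere. It is supported on the image of $\delta_\lambda$, and $h_\lambda\circ\delta_\lambda=h_1$. For small $\lambda$ it is supported in $M_o^\flat$, because $\varphi$ has compact support.

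Up to a constant, the integral of $h_\lambda$ against a test function $\psi$ is $\int_M\alpha(x)\Psi(x)\,dx$, where
\[\Psi(x)=\int_{\mf l}\varphi_\lambda(Y)\,\psi(xt\exp(Y)x^{-1})\,dY .\]
If $\Psi(x)\neq0$, then $xtx^{-1}$ lies in a fixed compact subset of the class of $t$. So $x\in CL$ for a fixed compact set $C$. For $c\in C$ there are only finitely many functions $Y\mapsto\psi(ct\exp(Y)c^{-1})$ on $\omega_t\cap\mf l$, and they have compact support. As $\varphi_\lambda$ is proper, $\Psi$ has compact support modulo $A_L=A_M$. Hence $h_\lambda$ is proper. We integrate $\Psi$ first over $L/A_L$ and then over $M/L$. The Weyl integration formula shows that $\theta_{h_\lambda}$ is a non-zero multiple of $i_L^M\theta_{\varphi_\lambda}$, with a factor independent of $\lambda$.

Step 3: The trace formula. For small $\lambda$ we apply Proposition~\ref{propTrace} to $M$. It shows that $I^M(\theta_{h_\lambda})$ exists and is the limit for $n\to\infty$ of
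\[J_n(\lambda)=\int_{X'_n}\int_{M^\sigma}h_\lambda(xhx^{-1})\tr\chi(h^{-1})\,dh\,dx .\]
We split the inner integral according to~\eqref{eqPieces} for $M$. On the piece of a conjugate $t'\in M^\sigma$ of $t$, the map $\delta_\lambda$ multiplies the measure by $|\lambda|^{m'}$, where $m'=\dim(\mf m\cap\mf d_{t'})^\sigma$. So every $J_n$ is a linear combination of the finitely many functions $|\lambda|^{m'}$. The same then holds for the pointwise limit.

Finally, $Q\cap G_{t'}$ is a parabolic subgroup of $G_{t'}$ with Levi factor $M_{t'}$, and $\sigma$ maps it to its opposite. Therefore $m'+N_t-N_L=\dim\mf d_{t'}^\sigma$, which is one of the $m_i$. Together with~\eqref{eqScaled} this finishes the proof.
\end{proof}

\section{The multiplicity formula}

\subsection{The geometric side}

For a quasi-character $\theta$ of bounded support we put
\[m(\theta)=\sum_{T\in\mc T}\frac1{|W_H(T)|}\int_{T^\natural}|W(G_t,T)|\,D^H(t)\,c_\theta(t)\tr\chi(t^{-1})\,dt .\]
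We write $|m|(\theta)$ for the same expression with the absolute value of the integrand. We call $\theta$ \emph{good} if $|m|(\theta)$ is finite and $I(\theta)$ exists and equals $m(\theta)$. The good quasi-characters form a vector space.

We record two observations about $t\in T^\natural$. First, $T$ is the centralizer of its split part in $G_t$. So it lies in a Borel subgroup of $G_t$, and~\eqref{eqLimit} applies. Secondly, for $t$ outside a set of measure zero the roots of $T$ in $G_t$ vanish on $\mf t^\sigma$. Then $\sigma$ sends each of them to its negative, and
\begin{equation}\label{eqGeneric}
\dim\mf h_t=\dim\mf t^\sigma+N_t .
\end{equation}

\begin{remark}\label{remWan}
For such a generic $t$ the identity component $S$ of $T^\sigma$ is central in $G_t$, and $(G_t,H_t)$ is a minimal pair in the sense of~\cite{Wan}. The tori $T$ which contribute at $t$ are the groups $B\cap\sigma(B)$, where $B$ is a Borel subgroup of $G_t$ whose $H_t$-orbit is open. Each of them arises from $|W(G_t,T)|$ Borel subgroups. So, with respect to the Haar measure of volume one on $S/Z$, the $H$-class of $t$ receives the weight
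\[\frac1{[Z_H(t):H_t]}\sum_B\frac1{[B\cap H_t:S]},\]
where $B$ runs through the open $H_t$-orbits. This count of open Borel orbits, divided by the orders of the stabilizers, is the weight in Wan's geometric multiplicity. Wan averages $c_{\theta,\mc O}(t)$ over a certain set of regular orbits. For balanced $\theta$ every such average is $c_\theta(t)$, since $t$ is regular or critical.
\end{remark}

\subsection{Comparison of the two sides}

\begin{proposition}\label{propGood}
Every balanced quasi-character of bounded support is good.
\end{proposition}

We begin with two special cases.

\begin{lemma}\label{lemRegular}
A quasi-character $\theta$ of bounded support is good if its support consists of regular semisimple elements.
\end{lemma}

\begin{proof}
We follow Kottwitz~\cite[Section 2]{Ko}. The function $\theta$ is locally constant on $G$. So for large $r$
\[\int_G\theta f_r=\int_H\theta(h)\tr\chi(h^{-1})f_H(h)\,dh,\qquad f_H=\sum_{\tau\in H\backslash\BB^\sigma}\frac{(-1)^{\dim\tau}}{\vol(H_\tau/Z)}1_{H_\tau}.\]
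Let $t\in H$ be regular in $G$ and put $T=G_t$. The orbital integral of $f_H$ over $H/T^\sigma$ is
\[\sum_\tau(-1)^{\dim\tau}\vol(T^\sigma_\tau/Z)^{-1},\]
where $\tau$ runs through the finitely many $T^\sigma$-orbits of simplices of $\BB^\sigma$ fixed by $t$. This fixed point set is convex, and it is non-empty if $T^\sigma/Z$ is compact. The sum is therefore $\vol(T^\sigma/Z)^{-1}$ if $T^\sigma/Z$ is compact. Otherwise it is empty or a multiple of the Euler characteristic of a non-zero lattice, so it vanishes. The Weyl integration formula on the set of $G$-regular elements of $H$ now gives
\[I(\theta)=\sum_{T\in\mc T}\frac1{|W_H(T)|}\int_{T^\sigma}D^H(t)\theta(t)\tr\chi(t^{-1})\,dt=m(\theta).\qedhere\]
\end{proof}

\begin{lemma}\label{lemInduced}
Let $M$ be a Levi subgroup. A quasi-character $\theta=i_M^G\theta'$ is good if $\theta'$ is a quasi-character of bounded support on $M$ whose support consists of elements which are regular and elliptic in $M$.
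\end{lemma}

\begin{proof}
Let $P$ be a parabolic subgroup with Levi factor $M$. By Proposition~\ref{propParabolic} and Lemma~\ref{lemRegular}, $I(\theta)$ is a sum of integrals over $T^\sigma$, indexed by the $H$-classes of pairs $(Q,T)$. Here $Q$ is a relevant conjugate of $P$, the group $T^\sigma/Z$ is compact, and $M_T=M_Q$. The weight of a pair is $[N_{H\cap Q}(T):T^\sigma]^{-1}$. For $T\in\mc T$ every parabolic subgroup with Levi factor $M_T$ is relevant. Collecting the terms for each $T$ we get
\[I(\theta)=\sum_{T\in\mc T}\frac1{|W_H(T)|}\int_{T^\natural}D^{M_T^\sigma}(t)\sum_Q\theta'_Q(t)\tr\chi(t^{-1})\,dt,\]
where $Q$ runs through the conjugates of $P$ with Levi factor $M_T$. The integrals converge absolutely. On the other hand, the definition of $i_M^G$ and~\eqref{eqLimit} give for $t\in T^\natural$
\[|W(G_t,T)|\,D^G(t)^{1/2}c_\theta(t)=D^{M_T}(t)^{1/2}\sum_Q\theta'_Q(t).\]
Let $\mf n$ be the nilradical of one $Q$. As $T^\sigma$-modules we have $\mf h/\mf m_T^\sigma\cong\mf n$ and $\mf g/\mf m_T=\mf n\oplus\sigma(\mf n)\cong\mf n\oplus\mf n$. Hence $D^H/D^{M_T^\sigma}=(D^G/D^{M_T})^{1/2}$ on $T^\natural$, and the integrands of $I(\theta)$ and $m(\theta)$ agree.
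\end{proof}

\begin{proof}[Proof of Proposition~\ref{propGood}]
We use induction on the maximum of $\dim\mf d_t$ over the semisimple $t$ in the support of $\theta$. If it is zero, we apply Lemma~\ref{lemRegular}.

We cover the support by finitely many sets $\Omega_t$, with $t$ in the support, on which the local expansion $\theta(t\exp(z+Y))=\mu(Y)$ is valid. It is enough to treat $\theta1_C$ for an invariant open and closed subset $C$ of one $\Omega_t$, and we may assume $\mf d_t\neq0$. Let $a$ be the characteristic function of $\{z\in\omega_{\mf z}\mid t\exp z\in C\}$. The quasi-character $\theta1_C-\theta[a,\mu,1]$ is balanced and vanishes near $t\exp\omega_{\mf z}$. So it is good by the induction hypothesis.

We write $\mu=\sum_d\mu_d$, where $\mu_d$ collects the orbits of dimension $2d$. For semisimple $y\in\Omega_t$ and a regular nilpotent orbit $\mc O$ of $\mf g_y$, Theorem~\ref{thmHC}(2) gives
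\begin{equation}\label{eqGermScaling}
c_{\theta[a,\mu_d,1],\mc O}(\delta_\lambda y)=|\lambda|^{N_y-d}\,c_{\theta[a,\mu_d,1],\mc O}(y).
\end{equation}
If $y$ is critical, then so is every $\delta_\lambda y$. Varying $\lambda$, we see that each $\theta[a,\mu_d,1]$ is balanced. So we may assume $\mu=\mu_d$, and we abbreviate $\theta_\lambda=\theta[a,\mu,\lambda]$. We have $d\leq N_t\leq m_i$ for all $i$.

Case 1: $d=m_i$ for some $i$. Then $t_i$ is critical and $\mu$ only involves regular orbits. Their coefficients agree, because $\theta$ is balanced. By~\ref{thmHC}(3) either $\mu=0$, or $\theta_1=i_T^G\phi$ for a maximal torus $T$ of a Borel subgroup of $G_t$ and a test function $\phi$ on $t\exp(\omega_t\cap\mf t)$. The connected centralizer of $t$ in $M_T$ is $T$. So the support of $i_T^{M_T}\phi$ is regular and elliptic in $M_T$, and $\theta_1$ is good by Lemma~\ref{lemInduced}.

Case 2: $d<m_i$ for all $i$. For every $\lambda$ the quasi-character $\theta_1-\theta_\lambda$ is balanced and vanishes near $t\exp\omega_{\mf z}$, so it is good. By Proposition~\ref{propHomogeneity}, $I(\theta_\lambda)$ exists for small $\lambda$ and tends to zero with $\lambda$. It remains to show that $|m|(\theta_\lambda)$ tends to zero along a sequence of $\lambda$.

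For $T\in\mc T$ the set $T^\sigma\cap\Omega_t$ is a finite union of sets $t'\exp(\omega_{t'}\cap\mf t^\sigma)$, where $t'\in T^\sigma$ is $H$-conjugate to some $t_i$. We fix one of them and put $e=\dim(\mf t^\sigma\cap\mf d_{t'})$. If $e=0$, then $m_i=N_t$. Hence $d<N_t$, and the integrand vanishes on this set.

Let $e>0$. The map $\delta_\lambda$ preserves $T^\natural$ and $W(G_y,T)$, and it multiplies the measure on our set by $|\lambda|^e$. For almost all $y$ it multiplies $D^H(y)$ by $|\lambda|^{m_i-e-N_y}$, by~\eqref{eqGeneric}. Together with~\eqref{eqGermScaling} the total factor is $|\lambda|^{m_i-d}$. Fix $\lambda$ with $|\lambda|<1$. Up to a null set, our set is the disjoint union of the images under the maps $\delta_{\lambda^j}$, $j\geq0$, of the part which lies outside the image of $\delta_\lambda$. That part contributes at most $|m|(\theta_1-\theta_\lambda)$, which is finite. So the contribution of our set to $|m|(\theta_{\lambda^n})$ is at most
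\[|m|(\theta_1-\theta_\lambda)\sum_{j\geq n}|\lambda|^{j(m_i-d)},\]
and this tends to zero. This finishes the proof.
\end{proof}

\begin{theorem}\label{thmMain}
Formula~\eqref{eqMain} holds for every balanced virtual representation $\pi$ of finite length, and its integrals converge absolutely.
\end{theorem}

\begin{proof}
The set of elements of $G$ which are compact modulo $Z$ is invariant, open and closed. It contains the supports of all $f_r$ and all groups $T^\sigma$ with $T\in\mc T$. Its image under $v_G$ is finite modulo $v_G(Z)$. Let $C$ be the part which lies over a set of representatives. Then $\theta=\Theta_\pi1_C$ is a balanced quasi-character of bounded support. We have $I(\theta)=\EP_H(\pi,\chi)$ by Theorem~\ref{thmResolution}, and $m(\theta)$ is the right hand side of~\eqref{eqMain}. Now apply Proposition~\ref{propGood}.
\end{proof}

\begin{corollary}\label{corCases}
Formula~\eqref{eqMain} holds in each of the following cases.
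\begin{enumerate}
\item $\Theta_\pi$ is constant on the stable classes of strongly regular elements.
\item $G$ is a product of groups $\GL_m(D)$, for division algebras $D$ of finite dimension over $F$.
\item $G$ is obtained from a connected reductive group $H$ by restriction of scalars from a quadratic \'etale $F$-algebra, and $\sigma$ is the Galois involution.
\end{enumerate}
If $\pi$ is a direct sum of irreducible supercuspidal representations, then the left hand side is $\dim\Hom_H(\pi,\chi)$.
\end{corollary}

\begin{proof}
In the first case the germ of $\Theta_\pi$ at $t$ is invariant under the adjoint group of $G_t$, so $\pi$ is balanced by~\ref{thmHC}(2) and (3). In the second case every $G_t$ is a group of the same kind and has at most one regular nilpotent orbit. In the third case $\dim\mf d_t^\sigma=\frac12\dim\mf d_t$, which exceeds $N_t$ unless $\mf d_t=0$. So there is no critical element. Finally, a supercuspidal representation is projective as a representation of $G^\flat$ with fixed action of $Z$. Hence its higher $\Ext$-groups over $H$ vanish.
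\end{proof}

\appendix
\section{An unbalanced example}

Let $F=\mathbb Q_5$ and $q=5$. Let $G=\SL_3(F)$, and let $H=\SO_3(F)$ be the split group defined by the sum of three squares. The restriction $\rho$ to $\SL_3(\mathbb F_q)$ of an irreducible cuspidal representation of $\GL_3(\mathbb F_q)$ is irreducible, because $3\nmid q-1$. Let $\pi_0=\ind_{\SL_3(o_F)}^G\rho$, and let $\pi_1$ be its conjugate by an element of $\GL_3(F)$ whose determinant has valuation one. Both are irreducible and supercuspidal.

\begin{proposition}
We have $\EP_H(\pi_0,1)=1$ and $\EP_H(\pi_1,1)=0$, but the right hand side of~\eqref{eqMain} is the same for $\pi_0$ and $\pi_1$. The formula still fails for one of them if $c_\pi(t)$ is replaced by the mean over a non-empty set of regular orbits which does not depend on $\pi$.
\end{proposition}

\begin{proof}
By Mackey theory $\Hom_H(\pi_j,1)$ is the product of the spaces $\Hom_{H_x}(\rho_x,1)$. Here $x$ runs through the $H$-orbits of vertices of type $j$, and $\rho_x$ is the conjugate of $\rho$ at $x$. Suppose $\sigma(x)\neq x$. Let $y$ be the midpoint of $[x,\sigma(x)]$ and let $w\neq x$ be a point of $[x,y]$ near $x$. The proof of Proposition~\ref{propMidpoint} also applies for $r=0$, as $p$ is odd. With (U2) it gives
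\[G_{w,0+}\subseteq G_{x,0+}G_{y,0+}\subseteq G_{x,0+}H .\]
So the image of $H_x$ in $G_x/G_{x,0+}$ contains the unipotent radical of a proper parabolic subgroup, and $x$ does not contribute.

The involution interchanges the types $1$ and $2$, so $\Hom_H(\pi_1,1)=0$. The fixed vertices of type $0$ are the unimodular lattices, and they form one $H$-orbit. Every element of $\SO_3(\mathbb F_q)$ has the eigenvalue $1$, so the character of $\rho$ vanishes on it unless it is unipotent. The character has the value $(q-1)(q^2-1)$ at the identity. It has the value $1$ at the $q^2-1$ other unipotent elements, which are regular in $\GL_3$. The group has order $q(q^2-1)$, and therefore $\dim\Hom_H(\pi_0,1)=1$.

A torus $T$ with $T^\natural\neq\emptyset$ is not elliptic, since a regular element of an elliptic torus does not have the eigenvalue $1$. So the centralizer of $T$ in $\GL_3(F)$ contains elements of every determinant, and $\Theta_{\pi_0}=\Theta_{\pi_1}$ on $T$. By~\eqref{eqLimit} the two geometric sides agree.

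For $t\neq1$ the group $G_t$ is a torus or $\GL_2(F)$ and has only one regular nilpotent orbit. So the modification only affects $t=1$, where there are three regular orbits. The open $H$-orbits of Borel subgroups correspond to the diagonalizations $\langle u,v,uv\rangle$ of the quadratic form, with $u,v\in F^\times/F^{\times2}$. These are the ten pairs with Hilbert symbol $(-u,-v)=1$. Each stabilizer has order four, so the point $t=1$ has weight $5/2$ by Remark~\ref{remWan}. The regular coefficients at $1$ are integers, being dimensions of spaces of Whittaker functionals~\cite{MW}. If we average over $n\leq3$ orbits, the two geometric sides therefore differ by an integral multiple of $5/(2n)$. This difference is never $1$.
\end{proof}

\end{document}
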